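\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Qu}[Thm]{Question}
\newtheorem*{Defi*}{Definition}
\theoremstyle{remark}
\newtheorem*{Not}{Notation}
\numberwithin{equation}{section}

\title[Pro-$p$ identities and free pro-$p$ subgroups]{Pro-$p$ groups
  with no identities and no free pro-$p$ subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  A pro-$p$ group that satisfies a pro-$p$ identity has no non-abelian
  free pro-$p$ subgroup.  The converse would be a Tits alternative
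  within the category of pro-$p$ groups.  We show that the converse is
  false, for every prime~$p$ and already for two-generator groups.
  The basic examples are the Fesenko groups.  Every finite $p$-group
  is a quotient of an open subgroup of such a group, while no closed
  section has positive rank gradient.

  Moreover, we prove that in the Fesenko groups and in the Nottingham
  group the solutions of any non-trivial pro-$p$ word form a set of
  Haar measure zero.  Thus every pair of elements of a Fesenko group
  satisfies a pro-$p$ relation, but each single relation holds with
  probability zero.  For the Nottingham group this extends a theorem
  of Szegedy from finite words to pro-$p$ words.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We are interested in the relation between the identities of a pro-$p$
group and its free subgroups.  Let $p$ be a prime and let $F_r$ be the
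free pro-$p$ group on $x_1,\ldots,x_r$.  The elements of $F_r$ are
called \emph{pro-$p$ words}, and those of the abstract subgroup
generated by $x_1,\ldots,x_r$ are called \emph{finite words}.  A
non-trivial pro-$p$ word $w$ is a \emph{pro-$p$ identity} of a pro-$p$
group $G$ if $w(g)=1$ for all $g\in G^r$.  It is a
\emph{probabilistic identity} of $G$ if the set
$\{g\in G^r\mid w(g)=1\}$ has positive Haar measure.

By the Tits alternative~\cite{Ti72}, a finitely generated linear group
either satisfies an identity or has a non-abelian free subgroup.
Whether the same dichotomy holds for finitely generated profinite
groups, with finite words and abstract free subgroups, is an open
problem; see~\cite{LaSh16}.  There are only countably many finite
words.  Hence, by Baire's theorem, a profinite group without abstract
free subgroups of rank~$2$ satisfies a finite word on a product of two
open cosets; compare~\cite{WiZe92}.  For finitely generated pro-$p$
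groups the dichotomy would therefore follow from Shalev's conjectures
that coset identities and probabilistic identities imply identities;
see~\cite[Conj.~2 and~3]{Sh00} and~\cite{KOTVW25}.

In this paper we settle the corresponding problem for pro-$p$ words and
free pro-$p$ groups:
\begin{quote}
  \emph{Does every finitely generated pro-$p$ group either satisfy a
    pro-$p$ identity or contain a non-abelian free pro-$p$ group?}
\end{quote}
We have not found the question recorded in exactly this form, but both
alternatives have been studied at length.
\begin{itemize}
\item Barnea and Larsen~\cite{BaLa99} proved that a non-abelian free
  pro-$p$ group has no faithful continuous linear representation over
  a local field.
\item Pro-$p$ identities for groups of $2\times2$ matrices over
  commutative pro-$p$ rings were obtained by Zubkov~\cite{Zu87}, by
  Ben-Ezra and Zelmanov~\cite{BEZe21} and, in full generality, by
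  Lubotzky and Shusterman~\cite{LuSh26}.  For matrices of any fixed
  size, a generic matrix argument shows that the existence of an
  identity common to \emph{all} such rings is equivalent to the
  absence of non-abelian free pro-$p$ subgroups over all of them;
  see~\cite{LuSh26}, where a proof for all sizes is also announced.
\item Golod--Shafarevich pro-$p$ groups and the Nottingham group
  contain non-abelian free pro-$p$ groups, by theorems of
  Zelmanov~\cite{Ze00} and Camina~\cite{Ca97}, respectively.
\end{itemize}
These results are consistent with a positive answer.  We show that the
answer is negative.

\begin{Defi*}
  Let $q\ge1$ be a power of~$p$.  We write $T_q$ for the group, under
  substitution, of all power series
  \[
  t+\sum\nolimits_{j\ge1}a_jt^{qj+1}\qquad\text{with $a_j\in\F_p$.}
  \]
  Thus $T_1$ is the \emph{Nottingham group}.  For $q>1$ the groups
  $T_q$ are the \emph{Fesenko groups}; they were introduced
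  in~\cite{Fe99} and studied further in~\cite{Gr05}.
\end{Defi*}

Recall that the \emph{rank gradient} of a finitely generated pro-$p$
group $G$ is the infimum of $(\mathrm{d}(U)-1)/\lvert G:U\rvert$ over
all open subgroups~$U$, where $\mathrm{d}(U)$ is the minimal number of
generators.  The group $F_r$ has rank gradient $r-1$.  A \emph{closed
  section} of $G$ is a quotient of a closed subgroup by a closed
normal subgroup.

\begin{Thm}\label{thm:main}
  Let $p$ be any prime and let $q>1$ be a power of~$p$.  Then $T_q$ is
  a finitely generated pro-$p$ group with the following properties.
  \begin{enumerate}[\rm (1)]
  \item Every finite $p$-group is a quotient of an open subgroup
    of~$T_q$.  In particular, $T_q$ satisfies no pro-$p$ identity.
  \item No closed section of $T_q$ has positive rank gradient.  In
    particular, $T_q$ contains no non-abelian free pro-$p$ group.
  \end{enumerate}
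\end{Thm}

One might hope to save the alternative by allowing coset identities or
probabilistic identities, as Baire's theorem does for finite words.
Our second result rules this out.

\begin{Thm}\label{thm:null}
  Let $q\ge1$ be a power of~$p$ and let $1\ne w\in F_r$.  Then
  $\{g\in T_q^{\,r}\mid w(g)=1\}$ has Haar measure zero.
\end{Thm}

For $q=1$ and finite words, this is Szegedy's theorem~\cite{Sz05}.
Probabilistic identities given by finite words have been excluded for
weakly branch groups by Ab\'ert~\cite{Ab05}, and for large pro-$p$
groups and further classes by Kionke, Otmen, Toti, Vannacci and
Weigel~\cite{KOTVW25}.  Together, our two theorems give the following
contrast.

\begin{Cor}\label{cor:contrast}
  Let $q>1$ and $r\ge2$.  Every $r$-tuple in $T_q$ satisfies some
  non-trivial pro-$p$ word.  However, for every countable set of
  non-trivial words in $F_r$, almost every $r$-tuple satisfies none of
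  them.
\end{Cor}

In particular, almost every tuple in $T_q$ generates a free abstract
subgroup.  The problem for finite words and Shalev's conjectures are
thus not decided by our examples.

The reason for the absence of identities is that free pro-$p$ groups
do appear once the coefficients $a_j$ are allowed to be indeterminates.

\begin{Thm}\label{thm:generic}
  Let $q\ge1$ be a power of~$p$, and let $Y_{ij}$, for $1\le i\le r$
  and $j\ge1$, be indeterminates over~$\F_p$.  Under substitution, the
  series $t+\sum_{j\ge1}Y_{ij}t^{qj+1}$, $1\le i\le r$, freely
  generate a free pro-$p$ group of rank~$r$.
\end{Thm}

Finally, we record two consequences for direct products and wreath
products.

\begin{Cor}\label{cor:products}
  Let $q>1$.
  \begin{enumerate}[\rm (1)]
  \item No finite direct power of $T_q$ contains $F_2$, whereas the
    countable Cartesian power $T_q^{\,\N}$ does.
  \item There is a two-generator pro-$p$ group with both properties
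    listed in Theorem~\ref{thm:main}.
  \end{enumerate}
\end{Cor}

\noindent\textit{Strategy and organisation.}
In Section~\ref{sec:subgroups} we prove part~(2) of
Theorem~\ref{thm:main}.  Commutator and power calculations, of the
kind made in~\cite{Fe99,Gr05}, yield the auxiliary fact that closed
subgroups of $T_q$ are finitely generated when $q>1$.  We then apply
results of Garaialde Oca\~na, Garrido and Klopsch~\cite{GGK20} on
normal subgroups of groups of positive rank gradient.

The main work lies in excluding identities.  In
Section~\ref{sec:generic} we prove Theorem~\ref{thm:generic}.  The use
of generic elements follows the example of generic matrices
in~\cite{Zu87}.  We differentiate a hypothetical relation and find
that its Fox derivatives annihilate the adjoint module.  By a
non-archimedean Weierstrass theorem this module is faithful for the
completed group algebra, and this forces the relation to be trivial.

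A non-zero polynomial can vanish identically on~$\F_p$, so
Theorem~\ref{thm:generic} does not by itself say anything about the
identities of~$T_q$.  In Section~\ref{sec:transfer} we replace the
indeterminates by high powers $t^d$.  These are almost invariant under
substitution when $d$ is $p$-adically small.  To control the errors we
introduce a family of groups that depends $p$-adically continuously
on~$d$.  This gives part~(1) of Theorem~\ref{thm:main} and
Theorem~\ref{thm:null}.  The corollaries are derived in
Section~\ref{sec:products}.

\section{Closed subgroups of the Fesenko groups}\label{sec:subgroups}

\subsection{Groups of power series}
It is convenient to record the series $tu$ by the unit~$u$.  Let $A$
be a commutative $\F_p$-algebra.  For $u\in1+tA[\![t]\!]$ let
$\sigma_u$ be the continuous $A$-algebra automorphism of $A[\![t]\!]$
with $\sigma_u(t)=tu$.  We put
\[
u*v=u\,\sigma_u(v),\qquad\text{so that}\qquad
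\sigma_{u*v}=\sigma_u\circ\sigma_v.
\]
This makes $1+tA[\![t]\!]$ into a group.  Every $\sigma_u$ preserves
$A[\![t^q]\!]$, because $\sigma_u(t^q)=t^qu^q$.  Hence
\[
T_q(A)=1+t^qA[\![t^q]\!]
\]
is a subgroup, and we identify $T_q$ with $T_q(\F_p)$.

The elements congruent to $1$ modulo $t^n$ form a normal subgroup,
whose cosets are the congruence classes modulo~$t^n$.  These subgroups
form a central series with factors of exponent dividing~$p$, so
finitely generated subgroups of the corresponding quotients are finite
$p$-groups.  Consequently every $r$-tuple in $T_q(A)$ determines a
homomorphism $F_r\to T_q(A)$ that is continuous for the $t$-adic
topology, and pro-$p$ words can be evaluated in $T_q(A)$.  Evaluation
commutes with homomorphisms of the coefficient ring.  The Haar measure
of $T_q$ makes the coefficients independent and uniformly distributed.

\begin{Not}
  Juxtaposition and ordinary exponents refer to the multiplication of
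  power series, and $u^{*k}$ is the $k$th power for the group law~$*$.
  We write $\ord_t$ for the order of a power series in~$t$, and
  $\Phi(H)$ for the Frattini subgroup of a pro-$p$ group~$H$.
\end{Not}

\subsection{Powers and commutators}
For the rest of this section let $q>1$, and put $s=t^q$.  The
\emph{depth} of $u\in T_q$ is $\nu(u)=\ord_s(u-1)$, and $\supp(u)$ is
the set of all $n\ge1$ such that $s^n$ occurs in~$u$.  For $n\in\N$ we
write $n=p^{\lambda(n)}n'$ with $p\nmid n'$.  From
$\sigma_u(s^n)=s^nu^{qn}$ we obtain
\begin{equation}\label{equ:shift}
  \ord_s\big(\sigma_u(s^n)-s^n\big)=n+q\,\nu(u)\,p^{\lambda(n)}.
\end{equation}

Fix an element $a\in T_q$ of depth $i<\infty$, and define
\[
\varphi\colon\N\to\N,\qquad
\varphi(n)=n+qi\,p^{\lambda(n)}=p^{\lambda(n)}(n'+qi).
\]
As $p$ divides $q$, we have $\lambda(\varphi(n))=\lambda(n)$ and
$\varphi(n)'=n'+qi$.  Thus $\varphi$ is injective and commutes with
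multiplication by~$p$.

\begin{Lem}\label{lem:depth}
  Let $v\in T_q$ have depth $j<\infty$.
  \begin{enumerate}[\rm (1)]
  \item We have $\nu(v^{*p})=pj$.
  \item If $j'>2i$, then
    $\nu([a,v])=\min\{\varphi(n)\mid n\in\supp(v)\}$.
  \end{enumerate}
\end{Lem}

\begin{proof}
  (1) We have $v^{*p}=v\,\sigma_v(v)\cdots\sigma_v^{\,p-1}(v)$.
  By~\eqref{equ:shift}, each factor is congruent to $v$ modulo
  $s^{(q+1)j}$.  The claim follows, since
  $\ord_s(v^p-1)=pj<(q+1)j$.

  (2) The depth of $[a,v]$ is the order in $s$ of
  \[
  a*v-v*a=a\big(\sigma_a(v)-v\big)-v\big(\sigma_v(a)-a\big).
  \]
  By~\eqref{equ:shift} and the injectivity of $\varphi$, the order of
  the first term on the right is the stated minimum.  This is at most
  $\varphi(j)$, and $\varphi(j)<qj$ because $(q-1)j'>qi$.  The second
  term has order at least $i+qj$.
\end{proof}

\subsection{Sections of positive rank gradient}

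\begin{Prop}\label{prop:fg}
  For $q>1$, every closed subgroup $H$ of $T_q$ is finitely generated.
\end{Prop}

\begin{proof}
  We may suppose that $H\ne1$, and we take the element $a$ above
  from~$H$.  Let $\Delta$ and $\Delta_1$ be the sets of depths of the
  non-trivial elements of $H$ and of $\Phi(H)$, respectively.  The
  factors of the depth filtration of $T_q$ have order~$p$.  Hence
  $\lvert H:\Phi(H)\rvert=p^{\lvert\Delta\smallsetminus\Delta_1\rvert}$,
  and we need to show that $\Delta\smallsetminus\Delta_1$ is finite.
  Lemma~\ref{lem:depth} gives $p\Delta\subseteq\Delta_1$.

  Write $z\preceq n$ if $n=p^x\varphi^y(z)$ for some $x,y\ge0$.
  Equivalently, $\lambda(z)\le\lambda(n)$, $z'\le n'$ and
  $z'\equiv n'$ modulo~$qi$.  With this order, $\N$ is a disjoint
  union of finitely many copies of $\N_0^2$.  By Dickson's lemma,
  every subset of $\N$ has only finitely many $\preceq$-minimal
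  elements.  Call $z$ \emph{persistent} if $\varphi^y(z)\in\Delta$ for
  all $y\ge0$.  Choose $J>2i$ such that $J>z'$ for every minimal
  element $z$ of the set of persistent numbers.  We claim that
  \begin{equation}\label{equ:claim}
    \varphi(j)\in\Delta_1\qquad\text{for all $j\in\Delta$ with $j'\ge J$.}
  \end{equation}

  We use induction on $\lambda(j)$.  There is an element $v\in H$ of
  depth $j$ with $\supp(v)\cap\Delta=\{j\}$.  Indeed, we can start
  from any element of depth~$j$ and go through the numbers
  $n\in\Delta$ with $n>j$ in increasing order, removing the term $s^n$
  by multiplying with a power of an element of $H$ of depth~$n$.  This
  process converges in~$H$.  By Lemma~\ref{lem:depth}, there is
  $n\in\supp(v)$ with
  \[
  \varphi(n)=\nu([a,v])\in\Delta_1\qquad\text{and}\qquad
  \varphi(n)\le\varphi(j).
  \]
  If $n=j$, we are done.  Otherwise $n>j$ and $n\notin\Delta$.  Then
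  $\varphi(n)\le\varphi(j)$ forces $\lambda(n)<\lambda(j)$, and hence
  $n'>j'\ge J$.  Repeated use of the induction hypothesis shows that
  $\varphi(n)$ is persistent.  So $\varphi(n)=p^x\varphi^y(z)$ for a
  minimal persistent number~$z$, and $y\ge1$ because
  $\varphi(n)'>J>z'$.  As $\varphi$ is injective, we get
  $n=p^x\varphi^{y-1}(z)\in\Delta$, a contradiction.  This
  proves~\eqref{equ:claim}.

  By~\eqref{equ:claim} and $p\Delta\subseteq\Delta_1$, all elements of
  $\{j\in\Delta\mid j'\ge J\}$ apart from the finitely many minimal
  ones lie in~$\Delta_1$.  For each of the finitely many values of
  $j'$ below~$J$, only the smallest $j\in\Delta$ with this value can
  lie outside~$\Delta_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part~(2)]
  By Proposition~\ref{prop:fg}, the group $T_q$ and all its closed
  sections are finitely generated.  A finitely generated pro-$p$ group
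  of positive rank gradient has an infinite closed normal subgroup of
  infinite index~\cite[\S2.3]{GGK20}, and no such subgroup is finitely
  generated~\cite[Thm.~1.1]{GGK20}.  Hence it cannot be a closed
  section of~$T_q$.  The last assertion follows, as every non-abelian
  free pro-$p$ group contains $F_2$.
\end{proof}

\section{Generic elements and the adjoint module}\label{sec:generic}

In this section we prove Theorem~\ref{thm:generic}.  From now on
$q\ge1$ is any power of $p$, and $F=F_r$.

\subsection{The adjoint module}
Let $A$ be an integral domain of characteristic~$p$, and let
$A[\varepsilon]$, with $\varepsilon^2=0$, be the ring of dual numbers.
Put $M=t^qA[\![t^q]\!]$.  The kernel of
$T_q(A[\varepsilon])\to T_q(A)$ is $1+\varepsilon M$, and
$(1+\varepsilon a)*(1+\varepsilon b)=1+\varepsilon(a+b)$.  For
$u\in T_q(A)$, with formal derivative $\dot u$, we have
\[
u*(1+\varepsilon a)=u+\varepsilon\,u\,\sigma_u(a)\qquad\text{and}\qquad
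(1+\varepsilon b)*u=u+\varepsilon\,b\,(u+t\dot u).
\]
Thus conjugation turns $M$ into a left $T_q(A)$-module, with
\begin{equation}\label{equ:adjoint}
  u\cdot a=\kappa(u)\,\sigma_u(a),\qquad\text{where}\quad
  \kappa(u)=\frac{u}{u+t\dot u}\in1+tA[\![t]\!].
\end{equation}
A compact subgroup $H$ of $T_q(A)$ acts on each truncation of $M$
through a finite quotient.  Hence $M$ is a module for the completed
group algebra $\F_p[\![H]\!]$.

We use Kaplansky's theorem~\cite{Ka50}: if $C$ is a compact subset of
a field $L$ with a non-archimedean absolute value, then every
continuous function $C\to L$ is a uniform limit of polynomial
functions.

\begin{Lem}\label{lem:faithful}
  For every compact subgroup $H$ of $T_q(A)$, the
  $\F_p[\![H]\!]$-module $M$ is faithful.
\end{Lem}

\begin{proof}
  Let $K$ be the field of fractions of~$A$, and equip $L=K(\!(t)\!)$
  with the $t$-adic absolute value.  Suppose that
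  $\mu\in\F_p[\![H]\!]$ annihilates~$M$.  We view $\mu$ as an
  $\F_p$-valued measure on~$H$.  Integration against $\mu$ is an
  $L$-linear functional on the continuous functions $f\colon H\to L$,
  and $\lvert\int f\,d\mu\rvert\le\max\lvert f\rvert$.

  The function $z\colon H\to L$, $u\mapsto(tu)^q$, is continuous,
  injective and nowhere zero.  By~\eqref{equ:adjoint},
  \[
  \int\kappa\,z^j\,d\mu=\mu\cdot t^{qj}=0\qquad\text{for all $j\ge1$.}
  \]
  Now let $f\colon H\to L$ be continuous.  Kaplansky's theorem,
  applied to $C=z(H)$, shows that $f/(\kappa z)$ is a uniform limit of
  polynomials in $z$ over~$L$.  Therefore $\int f\,d\mu=0$.  Taking
  for $f$ the characteristic functions of open cosets, we obtain
  $\mu=0$.
\end{proof}

\subsection{Differentiating a relation}
Let $N$ be a closed normal subgroup of $F$, and put $H=F/N$.  The
\emph{Fox derivatives} $\partial_iw\in\F_p[\![H]\!]$ of $w\in F$ are
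defined by the continuous homomorphism
\[
F\to\F_p[\![H]\!]^{\,r}\rtimes H,\qquad x_i\mapsto(e_i,x_iN),\qquad
w\mapsto\big((\partial_1w,\ldots,\partial_rw),\,wN\big),
\]
where $e_1,\ldots,e_r$ is the standard basis.  The next lemma is a
standard form of the Magnus embedding~\cite{Ma39}.

\begin{Lem}\label{lem:magnus}
  If $\partial_iw=0$ for all $w\in N$ and all~$i$, then $N=1$.
\end{Lem}

\begin{proof}
  Let $U$ be an open normal subgroup of $F$ containing~$N$, and let
  $\Gamma$ be the Cayley graph of $F/U$ with respect to
  $x_1,\ldots,x_r$.  We identify $\F_p[F/U]^r$ with the space of
  $1$-chains of~$\Gamma$.  The image of
  $(\partial_1w,\ldots,\partial_rw)$ in this space is, for a finite
  word~$w$, the path traced out by~$w$.  Since $U$ is the pro-$p$
  completion of the fundamental group of~$\Gamma$, the resulting map
  $U\to H_1(\Gamma,\F_p)$ has kernel $\Phi(U)$.  Thus $N\le U$ implies
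  $N\le\Phi(U)$.  By induction, $N$ lies in every term of the Frattini
  series of~$F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
  Let $A=\F_p[Y_{ij}\mid1\le i\le r,\ j\ge1]$, and put
  \begin{equation}\label{equ:generic}
    y_i=1+\sum\nolimits_{j\ge1}Y_{ij}t^{qj}\in T_q(A),\qquad
    y=(y_1,\ldots,y_r).
  \end{equation}
  Let $N$ be the kernel of $F\to T_q(A)$, $w\mapsto w(y)$.  We
  identify the image with $H=F/N$, and we have to show that $N=1$.

  Let $w\in N$.  Every $r$-tuple in $T_q(A[\varepsilon])$ is the image
  of $y$ under a ring homomorphism $A\to A[\varepsilon]$.  Hence $w$
  vanishes on all such tuples.  Given $a_1,\ldots,a_r\in M$, the
  module homomorphism $e_i\mapsto a_i$ induces a continuous
  homomorphism
  \[
  \F_p[\![H]\!]^{\,r}\rtimes H\to M\rtimes H\le T_q(A[\varepsilon]).
  \]
  It follows that
  \[
  1=w\big((1+\varepsilon a_1)*y_1,\ldots,(1+\varepsilon a_r)*y_r\big)
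  =1+\varepsilon\sum\nolimits_{i=1}^r\partial_iw\cdot a_i.
  \]
  As the $a_i$ are arbitrary, each $\partial_iw$ annihilates~$M$.
  Lemma~\ref{lem:faithful} gives $\partial_iw=0$, and
  Lemma~\ref{lem:magnus} gives $N=1$.
\end{proof}

\section{From generic elements to the groups over
  \texorpdfstring{$\F_p$}{Fp}}\label{sec:transfer}

In this section we complete the proof of Theorem~\ref{thm:main} and
establish Theorem~\ref{thm:null}.

\subsection{A family of interpolating groups}\label{subsec:family}
Let $R=\F_p[\![t,X_1,\ldots,X_m]\!]$, with maximal ideal~$\m$.  For
$d=(d_1,\ldots,d_m)\in\N_0^m$ and $u\in1+\m$, define a continuous
endomorphism $\sigma_u^d$ of $R$ by
\[
t\mapsto tu,\qquad X_k\mapsto X_k\,u^{d_k}\quad(1\le k\le m).
\]
It induces the identity on $\m/\m^2$, so it is an automorphism.  We
set $u*_dv=u\,\sigma_u^d(v)$ and $G_d=(1+\m,*_d)$.

\begin{Lem}\label{lem:family}
  Each $G_d$ is a pro-$p$ group, and the following hold.
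  \begin{enumerate}[\rm (1)]
  \item Let $w\in F$ and $u\in(1+\m)^r$, and let $P$ be a power
    of~$p$.  Modulo $\m^P$, the value $w(u)$ in $G_d$ depends only on
    $d$ modulo~$P$.
  \item The inclusion $T_q(\F_p[X_1,\ldots,X_m])\to G_0$ is a
    continuous homomorphism.
  \item If all $d_k$ are positive, then the substitution
    $\pi_d\colon R\to\F_p[\![t]\!]$ given by $t\mapsto t$ and
    $X_k\mapsto t^{d_k}$ induces a continuous homomorphism
    $G_d\to T_1$.
  \end{enumerate}
\end{Lem}

\begin{proof}
  Evaluating on $t$ and on the $X_k$, we find that
  $\sigma^d_{u*_dv}=\sigma_u^d\circ\sigma_v^d$.  Hence $*_d$ is
  associative.  It has the neutral element $1$, and left
  multiplications are bijective, so $G_d$ is a group.  Congruence
  modulo $\m^n$ is compatible with $*_d$, and the quotients have
  $p$-power order.  Thus $G_d$ is a pro-$p$ group.

  Since $u^P\equiv1$ modulo $\m^P$ for $u\in1+\m$, the group law
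  modulo $\m^P$ depends only on $d$ modulo~$P$.  This gives~(1).
  Part~(2) is clear, and (3) follows from
  $\pi_d\circ\sigma_u^d=\sigma_{\pi_d(u)}\circ\pi_d$.
\end{proof}

We order multi-indices $\beta\in\N_0^m$ first by their degree
$\lvert\beta\rvert=\sum_k\beta_k$ and then lexicographically.  This is
a well-order.  We write $\beta\cdot d=\sum_k\beta_kd_k$.

\begin{Lem}\label{lem:weights}
  Let $e,n\in\N_0$, $P\in\N$ and $c\in\N_0^m$.  For every sufficiently
  large multiple $D$ of $P$ there is $d\in\N^m$ such that $d\equiv c$
  modulo~$P$, all $d_k\ge D$, and
  \[
  \beta\cdot d+n<\min\{\gamma\cdot d,\,(e+1)D\}\qquad
  \text{whenever $\lvert\beta\rvert\le e$ and $\beta<\gamma$.}
  \]
\end{Lem}

\begin{proof}
  Put $b=c+P\,(B^m,B^{m-1},\ldots,B)$.  For $B$ large enough, we have
  $(\gamma-\beta)\cdot b>n$ for the finitely many pairs $\beta<\gamma$
  with $\lvert\beta\rvert=\lvert\gamma\rvert\le e$.  Now let
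  $D>e\max_kb_k+n$ be a multiple of~$P$, and take $d=b+(D,\ldots,D)$.
  For $\lvert\beta\rvert\le e$ we get
  $\beta\cdot d+n<(\lvert\beta\rvert+1)D$.  This gives the bound
  $(e+1)D$ and also covers the case
  $\lvert\gamma\rvert>\lvert\beta\rvert$.
\end{proof}

We apply these lemmata as follows.  Let $g=(g_1,\ldots,g_r)\in
T_q^{\,r}$ and $J\in\N$.  We take $m=rJ$, label the variables as
$X_{ij}$ with $1\le i\le r$ and $1\le j\le J$, and put
\begin{equation}\label{equ:deformation}
  \tilde g_i=g_i+\sum\nolimits_{j=1}^JX_{ij}t^{qj}\in1+\m,\qquad
  \tilde g=(\tilde g_1,\ldots,\tilde g_r).
\end{equation}
For $w\in F$ we write $W_d(w)=w(\tilde g)-1\in R$, where $w$ is
evaluated in~$G_d$.  If all entries of $d$ are positive multiples
of~$q$, then Lemma~\ref{lem:family} gives
\begin{equation}\label{equ:specialise}
  h=\pi_d(\tilde g)\in T_q^{\,r}\qquad\text{and}\qquad
  w(h)-1=\pi_d\big(W_d(w)\big).
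\end{equation}

\subsection{Finite sections}

\begin{Prop}\label{prop:sections}
  For every open normal subgroup $U$ of $F$ there is a continuous
  homomorphism $F\to T_q$ whose kernel is contained in~$U$.
\end{Prop}

\begin{proof}
  Let $y$ be the generic tuple~\eqref{equ:generic}.  The open normal
  subgroups $\{w\in F\mid w(y)\equiv1\bmod t^n\}$ have trivial
  intersection, by Theorem~\ref{thm:generic}.  By compactness, one of
  them is contained in~$U$; we fix the corresponding~$n$.

  We use \eqref{equ:deformation} with $g=(1,\ldots,1)$ and $J=n$.  Put
  $Z_{ij}=X_{ij}t^{qj}$ and $c_{ij}=qj$.  Since
  $\sigma_u^d(Z_{ij})=Z_{ij}u^{d_{ij}+c_{ij}}$, the power series in
  the $Z_{ij}$ with constant term $1$ form a closed submonoid of
  $G_d$, and hence a subgroup.  It contains each $\tilde g_i$.
  Therefore
  \[
  W_d(w)=\sum\nolimits_\beta a_\beta^d(w)\,Z^\beta\qquad
  \text{with $a_\beta^d(w)\in\F_p$.}
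  \]
  Modulo $t^n$, the tuple $\tilde g$ is $y$ with the variables
  renamed.  So, for each $w\in F\smallsetminus U$, there is $\beta$
  with $\lvert\beta\rvert<n$ and $a_\beta^0(w)\ne0$.

  Let $P$ be a power of $p$ with $P>n(1+qn)$.  The monomials $Z^\beta$
  with $\lvert\beta\rvert<n$ lie outside~$\m^P$.  By
  Lemma~\ref{lem:family}, we have $a_\beta^d(w)=a_\beta^0(w)$ for
  these~$\beta$ whenever $d\equiv0$ modulo~$P$.  By
  Lemma~\ref{lem:weights}, we can choose such a vector~$d$, with
  positive entries, so that
  \[
  \beta\cdot(d+c)<\gamma\cdot(d+c)\qquad
  \text{whenever $\lvert\beta\rvert<n$ and $\beta<\gamma$.}
  \]
  Then, for $\lvert\beta\rvert<n$, the coefficient of
  $t^{\beta\cdot(d+c)}$ in $\pi_d(W_d(w))$ equals $a_\beta^0(w)$.
  By~\eqref{equ:specialise}, the tuple $h=\pi_d(\tilde g)$ satisfies
  $w(h)\ne1$ for all $w\in F\smallsetminus U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part~(1)]
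  Every finite $p$-group has the form $Q=F/U$ for suitable $r$
  and~$U$.  By Proposition~\ref{prop:sections}, there are a closed
  subgroup $H$ of $T_q$ and a continuous epimorphism $H\to Q$.  Its
  kernel contains $H\cap V$ for some open normal subgroup $V$
  of~$T_q$.  Hence $Q$ is a quotient of $HV/V$, and so of the open
  subgroup~$HV$.  Pro-$p$ identities pass to closed sections, and each
  non-trivial pro-$p$ word takes a non-trivial value in some finite
  $p$-group.  Thus $T_q$ has no pro-$p$ identity.
\end{proof}

\subsection{Probabilistic identities}
For $g\in T_q^{\,r}$ and $D\in\N$, let $B_D(g)$ be the set of tuples
in $T_q^{\,r}$ that are congruent to $g$ modulo~$t^D$.  First we show
that a word cannot vanish to very high order on these balls.

\begin{Prop}\label{prop:order}
  Let $1\ne w\in F$ and $g\in T_q^{\,r}$.  Then there is $e\in\N_0$
  such that, for infinitely many $D\in\N$, some $h\in B_D(g)$
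  satisfies $w(h)\not\equiv1$ modulo $t^{(e+1)D}$.
\end{Prop}

\begin{proof}
  By Theorem~\ref{thm:generic}, some coefficient of $w(y)-1$ is a
  non-zero polynomial.  Choose $J$ such that this polynomial involves
  only variables $Y_{ij}$ with $j\le J$, and form $\tilde g$ as
  in~\eqref{equ:deformation}.  A non-zero polynomial remains non-zero
  when its variables are translated by constants.  Hence
  $W_0(w)\ne0$, by part~(2) of Lemma~\ref{lem:family}.  We write
  \[
  W_d(w)=\sum\nolimits_\beta f_\beta^d\,X^\beta\qquad
  \text{with $f_\beta^d\in\F_p[\![t]\!]$.}
  \]

  Let $\alpha$ be the least multi-index such that $f_\alpha^c\ne0$ for
  some $c\in(q\N_0)^m$, and fix such a vector~$c$.  Put
  $e=\lvert\alpha\rvert$ and $n=\ord_tf_\alpha^c$.  Let $P\ge q$ be a
  power of $p$ with $P>e+n$.  For a sufficiently large multiple $D$
  of~$P$, take $d\equiv c$ modulo $P$ as in Lemma~\ref{lem:weights}.
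  The entries of $d$ are positive multiples of~$q$, and we observe: 
  \begin{enumerate}[(a)]
  \item $f_\beta^d=0$ for $\beta<\alpha$, by the choice of $\alpha$;
  \item $\ord_tf_\alpha^d=n$, by part~(1) of Lemma~\ref{lem:family};
  \item $\gamma\cdot d>\alpha\cdot d+n$ for $\gamma>\alpha$, by the
    choice of~$d$.
  \end{enumerate}
  The tuple $h=\pi_d(\tilde g)$ lies in $B_D(g)$, and
  \eqref{equ:specialise} yields
  \[
  \ord_t\big(w(h)-1\big)
  =\ord_t\Big(\sum\nolimits_\beta f_\beta^d\,t^{\beta\cdot d}\Big)
  =\alpha\cdot d+n<(e+1)D.\qedhere
  \]
\end{proof}

Next we pass from one tuple in the ball to a positive proportion, by
the usual bound for polynomials of small degree over a finite field.

\begin{Lem}\label{lem:proportion}
  Let $w\in F$, $g\in T_q^{\,r}$, $e\in\N_0$ and $D\in\N$.  Suppose
  that $w(h)\not\equiv1$ modulo $t^{(e+1)D}$ for some $h\in B_D(g)$.
  Then $w$ is non-trivial on a proportion at least $p^{-e}$ of
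  $B_D(g)$.
\end{Lem}

\begin{proof}
  Choose $n$ with $1\le n<(e+1)D$ such that $t^n$ occurs in $w(h)$,
  and let $C\in\F_p[Y_{ij}]$ be the coefficient of $t^n$ in $w(y)$.
  For every $\xi$ in a coefficient ring~$A$, the map
  $u(t)\mapsto u(\xi t)$ is an endomorphism of $T_q(A)$.  Taking $\xi$
  to be a new indeterminate, we see that $C$ is homogeneous of
  weight~$n$ when $Y_{ij}$ is given the weight~$qj$.

  On $B_D(g)$ the variables of weight less than $D$ are fixed, and the
  others are free.  Each monomial of $C$ has degree at most $e$ in the
  free variables.  So $C$ defines a non-zero function on $B_D(g)$ that
  is given by a polynomial of degree at most~$e$.  We reduce this
  polynomial so that all exponents are less than~$p$, and select a
  monomial of maximal degree.  It involves at most $e$ variables, and
  its coefficient is unchanged when values are assigned to all other
  variables.  For each such assignment the function is therefore
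  non-zero at one or more of the remaining points, of which there are
  at most~$p^e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:null}]
  Let $\mathcal Z$ be the closed set $\{g\in T_q^{\,r}\mid w(g)=1\}$,
  and let $\mu$ be the Haar measure.  By the martingale convergence
  theorem,
  \[
  \lim_{D\to\infty}\frac{\mu(\mathcal Z\cap B_D(g))}{\mu(B_D(g))}=1
  \qquad\text{for almost all $g\in\mathcal Z$.}
  \]
  By Proposition~\ref{prop:order} and Lemma~\ref{lem:proportion}, for
  every $g$ there is an $e$ such that this ratio is at most
  $1-p^{-e}$ for infinitely many~$D$.  Hence $\mu(\mathcal Z)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:contrast}]
  By Theorem~\ref{thm:main}, no continuous homomorphism $F_r\to T_q$
  is injective when $r\ge2$.  The second assertion follows from
  Theorem~\ref{thm:null} and countable additivity.
\end{proof}

\section{Direct products and wreath products}\label{sec:products}

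Let $q>1$.  The property that all closed subgroups are finitely
generated passes to closed sections and to extensions.  As we saw in
Section~\ref{sec:subgroups}, it excludes closed sections of positive
rank gradient.

\begin{proof}[Proof of Corollary~\ref{cor:products}]
  (1) The assertion about finite powers follows from
  Proposition~\ref{prop:fg} and the preceding observation.  For each
  term $U$ of the Frattini series of $F_2$,
  Proposition~\ref{prop:sections} provides a homomorphism $F_2\to T_q$
  with kernel inside~$U$.  Together these embed $F_2$ in $T_q^{\,\N}$.

  (2) Let $g_1,\ldots,g_n$ generate $T_q$, where $n$ is a power of~$p$
  and repetitions are allowed.  In the wreath product $T_q\wr C_n$,
  let $G$ be the closed subgroup generated by $(g_1,\ldots,g_n)$ and a
  generator of~$C_n$.  All closed subgroups of $G$ are finitely
  generated, so $G$ has property~(2) of Theorem~\ref{thm:main}.  The
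  open subgroup $G\cap T_q^{\,n}$ contains all cyclic shifts of
  $(g_1,\ldots,g_n)$, and hence projects onto the first
  factor~$T_q$.  Thus $G$ also has property~(1).
\end{proof}

By Lemma~\ref{lem:depth}, the Fesenko groups are torsion-free, so the
finite $p$-groups in Theorem~\ref{thm:main} occur only as sections.
This leaves the following problem.

\begin{Qu}
  Suppose that every finite $p$-group is isomorphic to a subgroup of
  the pro-$p$ group~$G$.  Must $G$ contain a non-abelian free pro-$p$
  group?
\end{Qu}

\end{document}
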